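\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theor}{Theorem}[section]
\newtheorem*{theora}{Theorem A}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemm}[theor]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Rectifiability of the first variation]{Riesz Transforms and Rectifiability of the First Variation of Varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an $m$-dimensional varifold in an open subset of $\R^N$ whose first variation $\delta V$ is a Radon measure. We prove that the set where $\|\delta V\|$ has positive upper $(m-1)$-dimensional density is $(m-1)$-rectifiable. Nothing else is assumed: the codimension is arbitrary, and $V$ need not be rectifiable or satisfy any density bound. For $m=N$ this is the theorem of De Giorgi, Federer and Vol'pert on the jump set of a function of bounded variation. As an application, closed purely unrectifiable sets of finite $\HH^{m-1}$ measure are removable for stationary varifolds with bounded area ratios.
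\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper establishes a boundary rectifiability theorem for varifolds. For an integer rectifiable current, a classical theorem says that a boundary of finite mass is itself rectifiable \cite[4.2.16]{Fed}. A varifold has no orientation, and its boundary is visible only through the first variation of area. Since the first variation does not commute with projections, the methods used for currents do not apply. We will treat the question instead as one about a Riesz transform with a variable coefficient.

Fix integers $2\le m\le N$, and write
$$n=m-1.$$
We identify an $m$-dimensional subspace $S\in\mathbb G(N,m)$ with the orthogonal projection onto it, and set $S^\perp=Id-S$. An \emph{$m$-varifold} in an open set $U\subset\R^N$ is a Radon measure $V$ on $U\times\mathbb G(N,m)$. Its weight $\|V\|$ is its projection on $U$, and its \emph{first variation} is
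$$\delta V(X)=\int\Div_SX(y)\,dV(y,S),\qquad \Div_SX=\tr(S\,DX),\qquad X\in C^1_c(U;\R^N);$$
see \cite{All72}. The varifold is \emph{stationary} if $\delta V=0$. It has \emph{locally bounded first variation} if
\begin{equation}\label{eqfv}
\delta V(X)=\int X\cdot\eta\,d\sigma
\end{equation}
for a Radon measure $\sigma=\|\delta V\|$ and a Borel unit vector field $\eta$. We put
$$\Theta^{*n}(\sigma,x)=\limsup_{r\to0}\frac{\sigma(B(x,r))}{r^n},\qquad \Sigma_V=\{x\in U:\Theta^{*n}(\sigma,x)>0\}.$$
If $V$ is a smooth submanifold with boundary, then $\Sigma_V$ is its boundary and $\eta$ is the outer conormal there. In general, $\sigma|_{\Sigma_V}$ is the part of $\sigma$ that lives on sets of $\sigma$-finite $\HH^n$ measure.

A set is \emph{$n$-rectifiable} if countably many Lipschitz images of $\R^n$ cover $\HH^n$-almost all of it. It is \emph{purely $n$-unrectifiable} if it meets every such image in an $\HH^n$-null set. We can now state the main theorem.

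\begin{theor}\label{teo1}
If $V$ is an $m$-varifold with locally bounded first variation, then $\Sigma_V$ is $(m-1)$-rectifiable.
\end{theor}

One cannot expect the whole singular part of $\delta V$ to be rectifiable. Indeed, consider the product of $\R^{m-1}$ with the graph of a primitive of the Cantor function.

When $m=N$, a varifold with locally bounded first variation is a non-negative function $u\in BV_{loc}$, and $\delta V=-Du$. So Theorem \ref{teo1} extends the following result of De Giorgi, Federer and Vol'pert.

\begin{theora}[see {\cite[Chapter 3]{AFP}}]
If $u\in BV_{loc}(U)$, then the set where $|Du|$ has positive upper $(N-1)$-dimensional density is $(N-1)$-rectifiable.
\end{theora}

For $m<N$, the earlier results known to us require additional structure. Allard \cite{All75} studied varifolds whose boundary is prescribed to lie in a smooth $(m-1)$-manifold. Mantegazza \cite{Man} proved that the boundary is rectifiable for curvature varifolds with boundary, which are integral and have a weak second fundamental form. The closest work is that of De Masi \cite{DeM}, on rectifiable varifolds with free boundary on a smooth hypersurface. There the direction $\eta$ of the boundary term is the normal to the hypersurface, and so it is smooth. Under assumptions on the mean curvature and the density, he proved that the part of the boundary measure with positive \emph{lower} and finite upper $(m-1)$-density is rectifiable. Theorem \ref{teo1} needs no regularity of $V$ or $\eta$, and it allows the lower density of $\sigma$ to vanish. To the best of our knowledge it is new even for integral $2$-varifolds in $\R^3$.

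We obtain it from a more precise statement, which also restricts the diffuse part of $\delta V$. For a Radon measure $\mu$ let
$$\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad
\beta_\mu(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\Big(\frac{\dist(y,L)}r\Big)^2d\mu(y),$$
where $L$ ranges over affine $n$-planes. We say that $\mu$ has \emph{$n$-growth} if $\theta_\mu$ is bounded. The \emph{Jones--Wolff potential} and \emph{energy} of $\mu$ are
$$p_\mu(x)=\int_0^\infty\beta_\mu(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r,\qquad J(\mu)=\int p_\mu\,d\mu .$$
In $\R^{n+1}$ these quantities characterize the removable sets for Lipschitz harmonic functions, by the work of D\k{a}browski and Tolsa \cite{DT}.

\begin{theor}\label{teo2}
Let $V$ be an $m$-varifold with locally bounded first variation, and let $\sigma=\|\delta V\|$. Then $\sigma$-almost all of $\{x:\Theta^{*n}(\sigma,x)<\infty\}$ is covered by countably many compact sets $F_i$ such that $\sigma|_{F_i}$ has $n$-growth, $J(\sigma|_{F_i})<\infty$, and
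$$\limsup_{r\to0}\frac{\|V\|(B(x,r))}{r^m}<\infty\quad\text{for all }x\in F_i.$$
\end{theor}

Part of our argument parallels the way in which Prat, Puliatti and Tolsa \cite{PPT} treat the gradient of the single layer potential. They freeze the coefficients, so that the operator becomes an antisymmetric Riesz transform up to an error that can be summed over scales. They pass to a measure that approximates the given one at the stopping scales, and they add up the contributions by orthogonality. Here the variable coefficient is $\eta$. The monotonicity formula expresses the singular integral with kernel $(y-x)\cdot\eta(y)/|y-x|^{n+1}$ in terms of area ratios and of a non-negative term, which measures how far $V$ is from a cone. When $\eta$ is frozen the kernel is antisymmetric, and so this term is integrable with respect to $\sigma$.

There are two main differences from \cite{PPT}. First, $\eta$ is only measurable, so the freezing error is not absolutely summable. We bound it by a small multiple of the $L^2$ norm of a Riesz transform, and absorb it at the end. Second, we have no maximum principle, and we do not use the reflection and variational arguments of \cite{PPT}. Nor can we apply a solution of the David--Semmes problem (\cite{NToV}, or the preprint \cite{OAI} in higher codimension), since a priori we have only a one-sided bound for one scalar operator. These tools are replaced by two new estimates. Lemma \ref{leminv} shows that $\sigma$ is almost invariant under the translations of an $n$-plane when $V$ is almost conical. Proposition \ref{propJ} shows that such invariance controls the Jones--Wolff energy. The argument is outlined at the end of Section \ref{sec3}.

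Our application concerns removable singularities. Sets of zero $\HH^{m-1}$ measure are removable for minimal graphs, by De Giorgi and Stampacchia \cite{DGS}; see Harvey and Lawson \cite{HL} for more general minimal varieties. For Lipschitz harmonic functions, purely unrectifiable sets of finite measure in the critical dimension are also removable. This analogue of Vitushkin's conjecture is due to David and Mattila \cite{DM} in the plane, and to Nazarov, Tolsa and Volberg \cite{NToV2} in higher dimensions. We prove the corresponding statement for minimal varieties of any dimension and codimension.

\begin{theor}\label{teo3}
Let $E\subset U$ be relatively closed and purely $(m-1)$-unrectifiable, with locally finite $\HH^{m-1}$ measure. Let $V$ be an $m$-varifold in $U$ which is stationary in $U\setminus E$. Suppose that $\|V\|(B(x,r))\le Cr^m$ whenever $x\in E$ and $B(x,2r)\subset U$. Then $V$ is stationary in $U$.
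\end{theor}

The boundary of a half-plane shows that pure unrectifiability cannot be omitted.

\section{Preliminaries}

\subsection{General notation}
We write $a\lesssim b$ for $a\le Cb$; the parameters on which $C$ may depend are specified in each section. Balls are open, and $aB$ is the ball concentric with $B$ whose radius is $a$ times larger. For a matrix, $|\cdot|$ is the Hilbert--Schmidt norm. The standard differentiation and density theorems that we use can be found in \cite[Chapters 2 and 6]{Mat}. We fix the smooth function
$$\varphi(t)=e^{-1/(1-t)}\ \text{ for }t<1,\qquad\varphi(t)=0\ \text{ for }t\ge1.$$
Notice that $\varphi\le-\varphi'$ on $[0,\infty)$.

\subsection{Riesz transforms and the Jones--Wolff energy}
For a finite signed measure $\nu$ set
$$\RR_*\nu(x)=\sup_{t>0}\Big|\int_{|y-x|>t}\frac{y-x}{|y-x|^{n+1}}\,d\nu(y)\Big|.$$
For a vector measure, $\RR_*\nu$ denotes the sum of these functions over the components of $\nu$.

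\begin{theor}\label{teoGS}
Let $\mu$ be a compactly supported Radon measure in $\R^N$ with $n$-growth. The following hold, with constants depending only on $N$ and the growth constant.
\begin{itemize}
\item[(a)] $\|\RR_*\mu\|_{L^2(\mu)}^2\lesssim\|\mu\|+J(\mu)$.
\item[(b)] If $p_\mu\le1$ $\mu$-a.e., then $\mu\{\RR_*\nu>t\}\lesssim\|\nu\|/t$ for every finite signed measure $\nu$ and every $t>0$.
\end{itemize}
\end{theor}

Part (a) is the Main Lemma of Girela-Sarri\'on \cite{GS}. Under the assumption in (b), the Riesz transform is bounded in $L^2(\mu)$ by the main theorem of \cite{GS}. The weak type estimate then follows from \cite{NTrV}.

\begin{theor}\label{teoAT}
Let $\mu$ be a compactly supported Radon measure with $n$-growth and $J(\mu)<\infty$. Then $\mu$-almost all of $\{x:\Theta^{*n}(\mu,x)>0\}$ is contained in an $n$-rectifiable set.
\end{theor}

\begin{proof}
We use the corona decomposition of Azzam and Tolsa \cite{AT}, as stated for general $n$ in \cite{GS}. It splits the David--Mattila lattice of $\mu$ into trees. To each root $R$ it attaches a density $\theta_R$ and a bilipschitz image $\Gamma_R$ of $\R^n$, with these properties:
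\begin{itemize}
\item $\sum_R\theta_R^2\,\mu(R)\lesssim\|\mu\|+J(\mu)$;
\item $\theta_\mu(x,c\,\ell(Q))\lesssim\theta_R$ if $x\in Q$ and $Q$ belongs to the tree of $R$, where $\ell(Q)$ is the side length and $c>0$ is fixed;
\item $\mu$-almost every point of $R$ which belongs to no smaller root lies in $\Gamma_R$.
\end{itemize}
By the first property, $\sum_{R\ni x}\theta_R^2<\infty$ for $\mu$-a.e.\ $x$. If such a point belongs to infinitely many roots, then $\Theta^{*n}(\mu,x)=0$ by the second property. Almost all other points lie in $\bigcup_R\Gamma_R$.
\end{proof}

\subsection{The monotonicity formula}
Let $V$ satisfy \eqref{eqfv}. With $Y=(y-x)/r$, define
$$M(x,r)=\frac1{r^m}\int\varphi(|Y|^2)\,d\|V\|(y),\qquad
D(x,r)=\frac2{r^m}\int|\varphi'(|Y|^2)|\,|S^\perp Y|^2\,dV(y,S),$$
and consider the odd kernel $k_r(w)=r^{-n-1}\varphi(|w|^2/r^2)\,w$. The field $X=\varphi(|Y|^2)(y-x)$ has $\Div_SX=m\varphi+2\varphi'\,(|Y|^2-|S^\perp Y|^2)$. Hence $r\partial_rM=D-r^{-m}\delta V(X)$. Therefore, if $0<a\le r_0$ and $\overline B(x,r_0)\subset U$,
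\begin{equation}\label{eqmono}
M(x,a)+\int_a^{r_0}D(x,r)\frac{dr}r=M(x,r_0)+\int_a^{r_0}\!\!\int k_r(y-x)\cdot\eta(y)\,d\sigma(y)\frac{dr}r.
\end{equation}
The last term is a smoothly truncated Riesz transform, because
$$\int_a^\infty k_r(w)\frac{dr}r=\frac w{|w|^{n+1}}\int_0^1\chi_{\{|w|>at\}}\,\varphi(t^2)\,t^n\,dt.$$
In particular, for any finite signed measure $\nu$,
\begin{equation}\label{eqtrunc}
\Big|\int_a^{r_0}\!\!\int k_r(y-x)\,d\nu(y)\frac{dr}r\Big|\lesssim\RR_*\nu(x).
\end{equation}

\subsection{Riesz families}
We call a family of balls \emph{separated} if all the radii are integer powers of $2$, and any two of its balls with the same radius $R$ have centers at distance at least $R/4$. The next lemma plays the role of the orthogonality of martingale differences. It is of the type used in \cite{JNRT}, and we include the short proof.

\begin{lemm}\label{lemriesz}
Let $\sigma$ be a Radon measure, and let $\mathcal F$ be a separated family of balls of positive measure. For each $Q\in\mathcal F$, with radius $R_Q$, let $\psi_Q$ be supported in $10Q$, with $\Lip\psi_Q\le1/R_Q$ and $\int\psi_Q\,d\sigma=0$. Then, with a constant depending only on $N$,
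$$\sum_{Q\in\mathcal F}\frac1{\sigma(32Q)}\Big|\int g\,\psi_Q\,d\sigma\Big|^2\lesssim\|g\|_{L^2(\sigma)}^2.$$
\end{lemm}

\begin{proof}
By duality it is enough to show that $\|\sum a_Q\sigma(32Q)^{-1/2}\psi_Q\|^2_{L^2(\sigma)}\lesssim\sum a_Q^2$. Suppose that $R_P\le R_Q$ and that $10P$ meets $10Q$. Then $10P\subset32Q$. Since $\psi_P$ has mean zero, $|\int\psi_P\psi_Q\,d\sigma|\lesssim(R_P/R_Q)\,\sigma(10P)$. So this pair contributes at most
$$C\,\frac{R_P}{R_Q}\Big(a_P^2+a_Q^2\,\frac{\sigma(10P)}{\sigma(32Q)}\Big).$$
For fixed $P$ there are boundedly many such $Q$ of each radius. For fixed $Q$, the balls $10P$ of each radius have bounded overlap. Summing the geometric series gives the lemma.
\end{proof}

\section{The stopping function and the approximating measure}\label{sec3}

\subsection{The setting}
Let $V$ satisfy \eqref{eqfv}. By the differentiation theorem and inner regularity, every Borel subset of $\{\Theta^{*n}(\sigma,\cdot)<\infty\}$ with positive measure contains a compact set $F$ with $\sigma(F)>0$ such that, for some $C_0$ and $r_0\in(0,1)$,
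\begin{equation}\label{eqF}
0<\sigma(B(z,r))\le C_0r^n,\qquad\int_{B(z,r)}|\eta-\eta(z)|\,d\sigma\le\tfrac12\,\sigma(B(z,r))
\end{equation}
for all $z\in F$ and $0<r\le r_0$. We may assume that $W=\{\dist(\cdot,F)<3r_0\}$ has compact closure in $U$. We will use \eqref{eqfv} only inside $W$, and so \emph{we replace $\sigma$ by the finite measure $\sigma|_W$}.

We introduce three parameters $\Lambda\ge1$, $\rho\in(0,r_0)$ and $\ve\in(0,1)$. In Sections \ref{sec3}, \ref{sec4} and \ref{sec7}, constants may depend on $V$, $F$, $C_0$ and $r_0$. They never depend on $\Lambda$ or $\rho$, and they depend on $\ve$ only when we write $C(\ve)$.

For $z\in F$ we stop when the area ratio becomes large or when we reach the scale $\rho$:
$$s(z)=\sup\big(\{\rho\}\cup\{r\in[\rho,r_0]:M(z,r)>\Lambda\}\big).$$
Following David and Semmes \cite{DS}, we regularize this function by setting
$$d(x)=\inf_{z\in F}\big(|x-z|+s(z)\big),\qquad x\in\R^N.$$
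The function $d$ is $1$-Lipschitz, $d\ge\max(\rho,\dist(\cdot,F))$, and $d\le s$ on $F$. By \eqref{eqF},
\begin{equation}\label{eqgrowth}
\sigma(B(x,r))\lesssim r^n\quad\text{whenever }r\ge d(x)/10.
\end{equation}

Let $\omega$ be the normalized Lebesgue measure on $B(0,1/2)$. For $u$ in this ball write $x^u=x+d(x)u$, so that
$$|x^u-x|\le\tfrac12d(x),\qquad\tfrac12d(x)\le d(x^u)\le\tfrac32d(x).$$
The approximating measure $\mu$ is defined by
$$\int f\,d\mu=\iint f(x^u)\,d\omega(u)\,d\sigma(x).$$
It has compact support and the same total mass as $\sigma$.

\begin{lemm}\label{lemmu}
For all $y\in\R^N$ and $r>0$ we have $\theta_\mu(y,r)\lesssim\min(1,r/d(y))$. In particular, $J(\mu)<\infty$.
\end{lemm}

\begin{proof}
If $x^u\in B(y,r)$, then $|x-y|<r+\frac12(d(y)+|x-y|)$, and so
\begin{equation}\label{eqnear}
|x-y|<2r+d(y).
\end{equation}
For $r\ge d(y)/4$ this gives $\mu(B(y,r))\le\sigma(B(y,6r))\lesssim r^n$. For $r<d(y)/4$ we also have $d(x)\ge d(y)/2$, and thus
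$$\mu(B(y,r))\lesssim(r/d(y))^N\sigma(B(y,2d(y)))\lesssim r^n\,(r/d(y))^{N-n}.$$
The last assertion holds because $\beta_\mu^2\le\theta_\mu$, $d\ge\rho$, and $\mu$ is finite.
\end{proof}

\subsection{The two main estimates}
Set
$$\DD=\int_{\{d<r_0\}}\int_{d(x)}^{r_0}D(x,r)\,\frac{dr}r\,d\sigma(x).$$
The next two propositions bound $\DD$ and $J(\mu)$ in terms of each other.

\begin{prop}\label{propA}
We have $\DD\le C(\ve)+C\ve\,J(\mu)^{1/2}$.
\end{prop}

\begin{prop}\label{propB}
We have $J(\mu)\lesssim1+\Lambda\,\DD$.
\end{prop}

\begin{proof}[\bf Proof of Theorem \ref{teo2} using Propositions \ref{propA} and \ref{propB}]
Since $J(\mu)$ is finite, the two propositions give
\begin{equation}\label{eqJbound}
J(\mu)^{1/2}\le C(\ve)\Lambda^{1/2}+C\ve\Lambda.
\end{equation}

First we show that few points stop above the scale $\rho$. Let $A=1+8J(\mu)/\sigma(F)$ and $G=\{p_\mu\le A\}$, so that $\mu(G^c)\le\sigma(F)/8$. The potential $p_\mu$ is monotone and homogeneous of degree two in $\mu$. Hence Theorem \ref{teoGS}(b) applies to $A^{-1/2}\mu|_G$. It follows that, for a suitable constant $C_1$, the set
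$$\Omega=\{\RR_*(\eta\sigma)>C_1A^{1/2}\}$$
satisfies $\mu(\Omega)\le\sigma(F)/4$.

Suppose that $z\in F$ and $s(z)>\rho$. Then $M(z,s(z))\ge\Lambda$, by continuity. We apply \eqref{eqmono} with $x=z$ and $a=s(z)\ge d(z)$. By \eqref{eqgrowth}, replacing $z$ by $z^u$ in the last term of \eqref{eqmono} changes this term by at most $C\int_{d(z)}^\infty d(z)r^{-2}dr=C$. So \eqref{eqtrunc} yields
$$\Lambda\le C_2+C_2\,\RR_*(\eta\sigma)(z^u)\quad\text{for all }u\in B(0,1/2).$$
By \eqref{eqJbound} we can fix first $\ve$ small and then $\Lambda$ large, both independent of $\rho$, so that $\Lambda>C_2+C_2C_1A^{1/2}$. Then $z^u\in\Omega$ for all $u$, and hence
$$\sigma\{z\in F:s(z)>\rho\}\le\mu(\Omega)\le\sigma(F)/4.$$
Letting $\rho\to0$, we find that the compact set
$$F'=\{z\in F:M(z,r)\le\Lambda\text{ for }0<r\le r_0\}$$
has positive measure. The measure $\sigma'=\sigma|_{F'}$ has $n$-growth by \eqref{eqF}.

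For every $\rho$ we have $d=\rho$ on $F'$. Thus, if $x,z\in F'$, $r\ge\rho$ and $x\in B(z,r)$, then $x^v\in B(z^u,2r)$ for all $u,v$. Moreover, $\dist(x,L)^2\le\int\dist(x^v,L)^2d\omega(v)$ for every plane $L$, by convexity. So $\theta_{\sigma'}(z,r)\lesssim\theta_\mu(z^u,2r)$ and $\beta_{\sigma'}(z,r)\lesssim\beta_\mu(z^u,2r)$. Therefore
$$\int\!\!\int_\rho^\infty\beta_{\sigma'}(z,r)^2\,\theta_{\sigma'}(z,r)\,\frac{dr}r\,d\sigma'(z)\lesssim J(\mu).$$
The bound \eqref{eqJbound} does not depend on $\rho$, and so $J(\sigma')<\infty$.

We have shown that every Borel subset of $\{\Theta^{*n}(\sigma,\cdot)<\infty\}$ with positive measure contains a compact set of positive measure with the required properties. The theorem follows by exhaustion.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{teo1}]
Here $\sigma=\|\delta V\|$. For $\sigma$-a.e.\ $x\in F_i$ we have $\Theta^{*n}(\sigma|_{F_i},x)=\Theta^{*n}(\sigma,x)$. By Theorems \ref{teo2} and \ref{teoAT}, the set $\{0<\Theta^{*n}(\sigma,\cdot)<\infty\}$ is therefore the union of an $n$-rectifiable set and a $\sigma$-null set. By the density theorems, $\sigma$-null subsets of $\Sigma_V$ are $\HH^n$-null, and so is the set $\{\Theta^{*n}(\sigma,\cdot)=\infty\}$.
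\end{proof}

\subsection{Scheme of the proof of Propositions \ref{propA} and \ref{propB}}
Proposition \ref{propA} is proved in \emph{Section \ref{sec4}} by averaging \eqref{eqmono} and freezing $\eta$.

For Proposition \ref{propB} we cannot bound $\beta_\sigma$ by $D$ scale by scale. For example, a sum of nested half-planes in one $m$-plane has $D=0$ at all boundary points, although its boundary consists of several parallel $n$-planes. What survives in this example is translation invariance. So in \emph{Section \ref{sec5}} we introduce coefficients $\iota$ which measure the failure of this invariance, and we prove that their square function controls $J$. In \emph{Section \ref{sec6}} we bound $\iota_\sigma$ on doubling balls in terms of the deviation of $V$ from a cone and the weak oscillation of $\eta$. \emph{Section \ref{sec7}} adds up these local bounds.

\section{The freezing argument}\label{sec4}

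In this section we prove Proposition \ref{propA}. For a bounded Borel vector field $g$, let
$$\mathcal B(g)=\int_0^{r_0}\!\!\iint_{\{d(x)<r\}}k_r(y-x)\cdot g(y)\,d\sigma(x)\,d\sigma(y)\frac{dr}r.$$
Let $\mathcal B'(g)$ be the same integral with the condition $d(y)<r$ in place of $d(x)<r$. Both converge absolutely, since $d\ge\rho$. Integrating \eqref{eqmono} with $a=d(x)$ over $\{d<r_0\}$, and using that $M\ge0$, we get
\begin{equation}\label{eqDB}
\DD\le C+\mathcal B(\eta).
\end{equation}
If $|x-y|<r$ and exactly one of the two conditions holds, then one point $w\in\{x,y\}$ satisfies $r\le d(w)<2r$. So by \eqref{eqgrowth},
\begin{equation}\label{eqBB}
|\mathcal B(g)-\mathcal B'(g)|\lesssim\|g\|_\infty\int\!\!\int_{d(w)/2}^{d(w)}\theta_\sigma(w,r)\frac{dr}r\,d\sigma(w)\lesssim\|g\|_\infty.
\end{equation}

Write $\eta=\eta_1+g$, where $\eta_1$ is Lipschitz, $|\eta_1|\le1$ and $\|g\|_{L^2(\sigma)}\le\ve$. Since $k_r$ is odd,
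$$\mathcal B(\eta_1)+\mathcal B'(\eta_1)=\int_0^{r_0}\!\!\iint_{\{d(x)<r\}}k_r(y-x)\cdot\big(\eta_1(y)-\eta_1(x)\big)\,d\sigma(x)\,d\sigma(y)\frac{dr}r.$$
By \eqref{eqgrowth}, the inner double integral is at most $Cr\Lip\eta_1$ in modulus. Together with \eqref{eqBB}, this gives $|\mathcal B(\eta_1)|\le C(\ve)$.

It remains to estimate $\mathcal B'(g)$. We have $|\mathcal B'(g)|\le\int_{\{d<r_0\}}|g|\,|T|\,d\sigma$, where
$$T(y)=\int_{d(y)}^{r_0}\!\!\int k_r(x-y)\,d\sigma(x)\frac{dr}r.$$
We compare $k_r(x-y)$ with $k_r(x^v-y^u)$. For $r\ge d(y)$, both vanish unless $|x-y|<4r$, and they differ by at most $C(d(x)+d(y))r^{-n-1}$. Integrating in $v$ and using \eqref{eqtrunc} for $\mu$, we obtain, for every $u$,
$$|T(y)|\lesssim\RR_*\mu(y^u)+h(y),\qquad h(y)=\int_{d(y)}^\infty\int_{B(y,4r)}\frac{d(x)+d(y)}{r^{n+1}}\,d\sigma(x)\frac{dr}r.$$
In the last integral both $d(x)$ and $d(y)$ are at most $5r$. By Fubini and \eqref{eqgrowth},
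$$\int h\,d\sigma\lesssim\int\!\!\int_{d(w)/5}^\infty\frac{d(w)}r\,\theta_\sigma(w,4r)\frac{dr}r\,d\sigma(w)\lesssim1.$$
Now we integrate in $u$. By Cauchy--Schwarz, the bound $|g|\le2$, Lemma \ref{lemmu} and Theorem \ref{teoGS}(a),
$$|\mathcal B'(g)|\lesssim\ve\,\|\RR_*\mu\|_{L^2(\mu)}+1\lesssim\ve\,J(\mu)^{1/2}+1.$$
In view of \eqref{eqDB} and \eqref{eqBB}, this proves Proposition \ref{propA}. \qed

\section{The coefficients $\iota$ and the Jones--Wolff energy}\label{sec5}

In this section $\mu$ is an arbitrary finite Radon measure in $\R^N$, and constants depend only on $N$. Define
$$\iota_\mu(x,r)=\inf_L\,\sup_{\tau,f}\ r^{1-n}\Big|\int\partial_\tau f\,d\mu\Big|.$$
Here $L$ ranges over the $n$-dimensional linear subspaces, $\tau$ over the unit vectors of $L$, and $f$ over the functions in $C_c^\infty(B(x,r))$ with $\|\nabla^3f\|_\infty\le r^{-3}$. The infimum is attained, by lower semicontinuity. It is immediate that
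\begin{equation}\label{eqiota}
\iota_\mu(x,r)\lesssim\theta_\mu(x,r),\qquad
\iota_\mu(x,r)\le\Big(\frac{r'}r\Big)^{n+2}\iota_\mu(x',r')\ \text{ if }B(x,r)\subset B(x',r').
\end{equation}

\begin{prop}\label{propJ}
We have $\displaystyle J(\mu)\lesssim\int\!\!\int_0^\infty\iota_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)$.
\end{prop}

A related bound, in terms of square functions of odd kernels, was proved by different methods in \cite{JNT}. The idea here is the following. If $\mu$ is invariant along an $n$-plane, then its smoothed density increases with the radius, at a rate which controls $\beta_\mu^2$. In general there is an error which is linear in $\iota_\mu$, but which becomes quadratic after integration against $\mu$.

\begin{proof}
Fix $r>0$. Write $Y=(y-x)/r$, and abbreviate $\varphi=\varphi(|Y|^2)$ and $\varphi'=\varphi'(|Y|^2)$. Set
$$\vartheta(x,r)=r^{-n}\int\varphi\,d\mu(y),\qquad K(x)=r^{-n}\int\varphi\,Y\,d\mu(y).$$
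Take a smooth non-negative partition of unity $\{\psi_i\}$ of $\R^N$ such that $\supp\psi_i\subset B(x_i,r)$, $|\nabla^l\psi_i|\lesssim r^{-l}$ for $l\le3$, and the balls $B_i=B(x_i,2r)$ have bounded overlap. Let $L_i$ be optimal for $\iota_i=\iota_\mu(x_i,2r)$, and let $P_i$ be the projection onto $L_i$. We write $\iota=\iota_\mu(x,4r)$, so that $\iota_i\lesssim\iota$ for $x\in B_i$. Put
$$\gamma_i(x)=2r^{-n}\int|\varphi'|\,|P_i^\perp Y|^2\,d\mu(y).$$
Using the plane $x+L_i$ in the definition of $\beta_\mu$, we see that
\begin{equation}\label{eqbeta}
\beta_\mu(x,r/2)^2\,\theta_\mu(x,r/2)\lesssim\vartheta\,\gamma_i.
\end{equation}
Direct differentiation gives
$$r\partial_r\vartheta=-r^{-n}\int\big(n\varphi+2\varphi'|Y|^2\big)d\mu,\qquad
r\Div_{L_i}K=-r^{-n}\int\big(n\varphi+2\varphi'|P_iY|^2\big)d\mu.$$
So $r\partial_r\vartheta=\gamma_i+r\Div_{L_i}K$ for every $i$. We multiply by $\psi_i\vartheta$, sum over $i$, and integrate. By the product rule,
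\begin{equation}\label{eqsplit}
\int\vartheta\,r\partial_r\vartheta\,d\mu=\sum_i\int\psi_i\vartheta\gamma_i\,d\mu+I_1-I_2-I_3,
\end{equation}
where
\begin{gather*}
I_1=\sum_i\int r\Div_{L_i}(\psi_i\vartheta P_iK)\,d\mu,\qquad
I_2=\sum_i\int\psi_i\,r\nabla\vartheta\cdot P_iK\,d\mu,\\
I_3=\sum_i\int\vartheta\,r\nabla\psi_i\cdot P_iK\,d\mu.
\end{gather*}

\medskip\noindent{\bf Estimate of $I_1$ and $I_2$.}
Let $\varphi_1(t)=-\frac12\int_t^1\varphi$. Then $\varphi\,Y\cdot\tau=r\partial_\tau[\varphi_1(|Y|^2)]$, where the derivative is taken in $y$. We apply the definition of $\iota_i$ to $\varphi(|Y|^2)$, to $\varphi_1(|Y|^2)$, and to the derivatives of the latter in $x$. We get
\begin{equation}\label{eqPK}
r|P_i\nabla\vartheta|+\sum_{l=0}^3r^l|\nabla^l(P_iK)|\lesssim\iota_i\quad\text{on }B(x_i,r).
\end{equation}
Thus $|I_2|\lesssim\int\iota^2d\mu$. It also follows that $|\nabla^3(\psi_i\vartheta P_iK)|\lesssim r^{-3}\iota_i\,r^{-n}\mu(B_i)$. Applying the definition of $\iota_i$ a second time, now to the components of $\psi_i\vartheta P_iK$, we obtain
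$$|I_1|\lesssim\sum_i\iota_i^2\,\mu(B_i)\lesssim\int\iota^2d\mu.$$

\medskip\noindent{\bf Estimate of $I_3$.}
Since $\sum_i\nabla\psi_i=0$,
$$I_3=\sum_{i,j}\int\psi_j\,\vartheta\;r\nabla\psi_i\cdot(P_i-P_j)K\,d\mu.$$
We claim that, at every $x\in\supp\psi_i\cap\supp\psi_j$,
\begin{equation}\label{eqclaim}
\vartheta\,|(P_i-P_j)K|\lesssim\iota^2+\iota\,(\vartheta\gamma_j)^{1/2}.
\end{equation}
If $\gamma_j\ge\vartheta/2$, this is clear, because the left side is at most $C\vartheta\iota$ by \eqref{eqPK}. Suppose that $\gamma_j<\vartheta/2$. For a unit vector $\tau\in L_i$, write $\tau-P_j\tau=av$, with $a\ge0$ and $v$ a unit vector orthogonal to $L_j$. Consider the function $f(y)=\varphi\,Y\cdot v$. We have
$$r^{1-n}\int\partial_vf\,d\mu=r^{-n}\int\big(\varphi+2\varphi'(Y\cdot v)^2\big)d\mu\ge\vartheta-\gamma_j\ge\vartheta/2.$$
On the other hand, $a\,\partial_vf=\partial_\tau f-\partial_{P_j\tau}f$. Hence $a\vartheta\lesssim\iota_i+\iota_j$. As $L_i$ and $L_j$ have the same dimension, this means that $\vartheta|P_i-P_j|\lesssim\iota$. Finally, by \eqref{eqPK}, Cauchy--Schwarz and the inequality $\varphi\le|\varphi'|$,
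$$|K|\le|P_jK|+|P_j^\perp K|\lesssim\iota+(\vartheta\gamma_j)^{1/2}.$$
This proves \eqref{eqclaim}. Consequently,
$$|I_3|\le\frac12\sum_j\int\psi_j\vartheta\gamma_j\,d\mu+C\int\iota^2d\mu.$$

\medskip
Inserting these estimates in \eqref{eqsplit} and using \eqref{eqbeta}, we arrive at
$$c\int\beta_\mu(x,r/2)^2\,\theta_\mu(x,r/2)\,d\mu\le\frac r2\,\frac d{dr}\int\vartheta(x,r)^2d\mu+C\int\iota_\mu(x,4r)^2d\mu.$$
Integrate against $dr/r$ over $[r_1,r_2]$. The first term on the right contributes at most $\frac12\int\vartheta(x,r_2)^2d\mu\le r_2^{-2n}\|\mu\|^3$. We conclude by letting $r_1\to0$ and $r_2\to\infty$.
\end{proof}

\section{Almost invariance of the first variation}\label{sec6}

In this section $V$ is any varifold satisfying \eqref{eqfv}, and constants depend only on $N$ and $b$.

\begin{lemm}\label{leminv}
Let $Q=B(z,R)$ be such that $10Q$ has compact closure in $U$ and $0<\sigma(10Q)\le b\,\sigma(Q)$. Let $e\in\R^N$ satisfy $\frac12\le|e|\le1$, and set
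\begin{align*}
\alpha&=R^{-n}\sup\Big\{\Big|\int f\,(\eta-e)\,d\sigma\Big|:\ \supp f\subset10Q,\ \Lip f\le1/R\Big\},\\
I(x)&=R^{-m-1}\int_{\{y\in10Q\}}|S^\perp(y-x)|\,dV(y,S).
\end{align*}
Then
$$\iota_\sigma(z,R)\lesssim\Delta,\qquad\text{where}\quad\Delta=\alpha+\frac1{\sigma(Q)}\int_{10Q}I\,d\sigma.$$
\end{lemm}

Comparing the monotonicity formula at several centers to produce directions of almost invariance is the cone splitting principle, used quantitatively by Naber and Valtorta \cite{NV} for stationary varifolds. Here we need invariance of $\sigma$ rather than of $V$. We also need an estimate which is linear in $V$ and does not involve its mass, because the density of $\sigma$ may be arbitrarily small compared with that of $V$.

The proof occupies the rest of the section. After rescaling and multiplying $V$ by a constant, we may assume that $Q=B(0,1)$ and $\sigma(Q)=1$. Write $B=10Q$. By \eqref{eqiota}, we may also assume that $\Delta$ is small. We write $a\doteq a'$ if $|a-a'|\lesssim\Delta$.

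\subsection{Some identities}
Choose $x_0\in Q$ with $I(x_0)\le\Delta$, and put $Y=y-x_0$. Consider the seminorm
$$[w]=\int_{\{y\in B\}}|S^\perp w|\,dV(y,S),\qquad w\in\R^N.$$
By the triangle inequality, $[x-x_0]\le I(x)+\Delta$. We call a subspace $L$ \emph{admissible} if $[w]\lesssim\Delta|w|$ for all $w\in L$. The implicit constant will be increased at most $n+1$ times.

Let $L$ be admissible, of dimension $k\le n$, and let $P$ be the projection onto $L$. Write
$$Z=Z(y)=P^\perp Y,\qquad e_\perp=P^\perp e,\qquad\zeta=|S^\perp P|+|S^\perp Z|.$$
Then
\begin{equation}\label{eqzeta}
\int_{\{y\in B\}}\zeta\,dV\lesssim\Delta,\qquad[Z(x)]\lesssim I(x)+\Delta\quad\text{for }x\in B.
\end{equation}
If $X\in C_c^\infty(B;\R^N)$ and $|DX|\lesssim1$, then we can freeze $\eta$ in \eqref{eqfv}, by the definition of $\alpha$:
$$\int\Div_SX\,dV\doteq\int X\cdot e\,d\sigma.$$
We apply this to four vector fields. In each case we replace $\Div_SX$ by a function of $y$ alone, with an error $O(\zeta)$. Let $h\in C_c^\infty(B)$ satisfy $|\nabla h|\lesssim1$.

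For a unit vector $\tau\in L$, the field $X=h\tau$ gives
\begin{equation}\label{id1}
\int\partial_\tau h\,d\|V\|\doteq(\tau\cdot e)\int h\,d\sigma.
\end{equation}
Since $\tr(SP^\perp)=m-k+|S^\perp P|^2$, the field $X=hZ$ gives
\begin{equation}\label{id2}
\int\big((m-k)h+Z\cdot\nabla h\big)\,d\|V\|\doteq\int h\,(Z\cdot e)\,d\sigma.
\end{equation}
Suppose next that $h=H(PY,|Z|^2)$, where $H(\cdot,t)$ is smooth in both variables and has bounded gradient. Then $\nabla h=P\nabla h+2(\partial_tH)Z$, so that $|S^\perp\nabla h|\lesssim\zeta$. The field $X=he_\perp$ gives
\begin{equation}\label{id3}
2\int(\partial_tH)\,(Z\cdot e)\,d\|V\|\doteq|e_\perp|^2\int h\,d\sigma.
\end{equation}

Finally, suppose that $k=n$, and let $v$ be a unit vector orthogonal to $L$ and to $e$. Then, for general $h$,
\begin{equation}\label{id4}
|e_\perp|^2\int h\,(Z\cdot v)\,d\sigma\doteq0.
\end{equation}
To see this, take $X=h\,AY$, where $Aw=(v\cdot w)e_\perp-(e_\perp\cdot w)v$. We have $X\cdot e=|e_\perp|^2h\,(Z\cdot v)$. Since $A$ is antisymmetric, $\Div_SX=\nabla h\cdot SAY$. The vector $AY=AZ$ has length at most $2|Z|$. For $Z\ne0$ it is orthogonal to the $m$-dimensional space $S'=L+\R Z$. Moreover, $|SS'^\perp|^2=m-\tr(SS')=|S^\perp S'|^2$. Hence
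$$|SAY|\le2|Z|\,|S^\perp S'|\le2|Z|\,|S^\perp P|+2|S^\perp Z|\lesssim\zeta,$$
and \eqref{id4} follows.

We can now eliminate $\|V\|$ between \eqref{id2} and \eqref{id3}. Let $\Phi(t)=\varphi(t/9)$. Below, $\Phi$ and its derivatives are evaluated at $|Y|^2$. Notice that $\int\Phi\,d\sigma\gtrsim1$, since $|Y|<2$ on $Q$. Apply \eqref{id2} with $h=2\Phi'\,(Z\cdot e)$, and \eqref{id3} with $h=(n-k)\Phi+2|Z|^2\Phi'$. In both cases the integrand on the left side is
$$2\,(Z\cdot e)\big((m-k+1)\Phi'+2|Z|^2\Phi''\big).$$
Comparing the right sides, we get
\begin{equation}\label{id5}
2\int|\Phi'|\,\big(|e_\perp|^2|Z|^2-(Z\cdot e)^2\big)\,d\sigma\doteq(n-k)\,|e_\perp|^2\int\Phi\,d\sigma.
\end{equation}
The expression in parentheses on the left equals $|e_\perp\wedge Z|^2$.

\subsection{The choice of the plane}
We claim that there is an admissible subspace $L$ of dimension $n$ with
\begin{equation}\label{eqPe}
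|Pe|\lesssim\Delta.
\end{equation}

First we construct one with $|e_\perp|\gtrsim1$, starting from $L=\{0\}$. Suppose that $L$ is admissible, $k<n$ and $|e_\perp|\gtrsim1$. Since $\Delta$ is small, \eqref{id5} shows that $\int_B|e_\perp\wedge Z|^2d\sigma\gtrsim1$. The integrand is bounded and $\sigma(B)\le b$. So $|e_\perp\wedge Z|\gtrsim1$ on a subset of $B$ of measure $\gtrsim1$, and this subset contains a point $x$ with $I(x)\lesssim\Delta$. For $w=Z(x)$ we have $w\perp L$, $|w|\gtrsim1$, and $[w]\lesssim\Delta$ by \eqref{eqzeta}. Thus $L+\R w$ is admissible. The distance from $e$ to this space is $|e_\perp\wedge w|/|w|\gtrsim1$. After $n$ steps we reach $k=n$.

For the plane just found, let $\kappa=\int_B|Z\cdot e|\,d\sigma$. We show next that
\begin{equation}\label{eqtilt}
|Pe|\lesssim\kappa+\Delta.
\end{equation}
We may assume that $\kappa$ is small. Let $\tau\in L$ be a unit vector, and set $h_0=\Phi(|Y|^2)$ and $h_1=h_0+Z\cdot\nabla h_0=\Phi+2|Z|^2\Phi'$. The operators $\partial_\tau$ and $Z\cdot\nabla$ commute. So by \eqref{id1} for $h_1$ and \eqref{id2} for $\partial_\tau h_0$,
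$$(\tau\cdot e)\int h_1\,d\sigma\doteq\int\partial_\tau h_1\,d\|V\|\doteq\int\partial_\tau h_0\,(Z\cdot e)\,d\sigma=O(\kappa).$$
By \eqref{id5} with $k=n$, we have $\int|\Phi'||Z|^2d\sigma\lesssim\kappa+\Delta$. Hence $\int h_1\,d\sigma\gtrsim1$, and \eqref{eqtilt} follows.

If $\kappa\le\Delta$, this proves the claim. Suppose that $\kappa>\Delta$. Since $\int_B(I+\Delta)\,d\sigma\le(1+b)\Delta$, there is $x\in B$ such that $w=Z(x)$ satisfies $w\cdot e\ne0$ and
$$\frac{[w]}{|w\cdot e|}\lesssim\frac{I(x)+\Delta}{|w\cdot e|}\le\frac{(1+b)\Delta}\kappa.$$
For $\tau\in L$, put $\tau'=\tau-\frac{\tau\cdot e}{w\cdot e}\,w$. Then $\tau'\perp e$, and $|\tau'|\ge|\tau|$ because $w\perp L$. Also $[\tau']\lesssim\Delta|\tau|$, by \eqref{eqtilt}. So the vectors $\tau'$ form an admissible $n$-dimensional subspace orthogonal to $e$, and the claim holds in this case too.

\subsection{End of the proof of Lemma \ref{leminv}}
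Let $L$ be as in \eqref{eqPe}, and let $P$, $Z$, $e_\perp$ refer to this plane. Then $|e_\perp|\gtrsim1$, and \eqref{id1} becomes
\begin{equation}\label{id6}
\int\partial_\tau h\,d\|V\|\doteq0\quad\text{for all unit vectors }\tau\in L.
\end{equation}
Fix such a $\tau$, and let $f\in C_c^\infty(Q)$ with $\|\nabla^3f\|_\infty\le1$. We have to show that $\int\partial_\tau f\,d\sigma\doteq0$.

Let $\chi$ be a smooth function equal to $1$ on $(-\infty,4]$ and to $0$ on $[9,\infty)$. Put $g(y)=f(x_0+PY)$ and $f_0=g\,\chi(|Z|^2)$. The function $f-f_0$ vanishes where $Z=0$, and it is supported in $\{|PY|\le2,\ |Z|\le3\}$. Therefore $f-f_0=Z\cdot\Xi$, where
$$\Xi(y)=\chi(|Z|^2/4)\int_0^1P^\perp\nabla(f-f_0)(x_0+PY+tZ)\,dt.$$
The field $\Xi$ is supported in $B$, and $\|\Xi\|_{C^2}\lesssim1$. Let $\{v_l\}$ be an orthonormal basis, possibly empty, of $(L+\R e)^\perp$. Expanding $\Xi$ in terms of $e_\perp$ and the $v_l$, we obtain
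$$f=f_0+\xi\,(Z\cdot e)+\sum_l\xi_l\,(Z\cdot v_l),\qquad\|\xi\|_{C^2}+\|\xi_l\|_{C^2}\lesssim1.$$
Recall that $\partial_\tau Z=0$. By \eqref{id3}, \eqref{id2} and \eqref{id6},
\begin{align*}
|e_\perp|^2\int\partial_\tau f_0\,d\sigma&\doteq\int\partial_\tau\big[2g\,\chi'(|Z|^2)\,(Z\cdot e)\big]\,d\|V\|\doteq0,\\
\int\partial_\tau\xi\,(Z\cdot e)\,d\sigma&\doteq\int\partial_\tau\big[\xi+Z\cdot\nabla\xi\big]\,d\|V\|\doteq0.
\end{align*}
Finally, $\int\partial_\tau\xi_l\,(Z\cdot v_l)\,d\sigma\doteq0$ by \eqref{id4}. This proves the lemma. \qed

\section{Proof of Proposition \ref{propB}}\label{sec7}

We return to the setting of Section \ref{sec3}.

\subsection{From $\mu$ to $\sigma$}
We apply Proposition \ref{propJ} to the approximating measure $\mu$. For $r<d(y)$ we have $\iota_\mu(y,r)\lesssim r/d(y)$ by Lemma \ref{lemmu}, so these scales contribute at most a constant. For $r\ge d(y)$, the definition of $\mu$ and \eqref{eqnear} give
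$$\iota_\mu(y,r)\le\iota_\sigma(y,r)+Ca(y,r),\qquad a(y,r)=r^{-n-1}\int_{B(y,3r)}d(x)\,d\sigma(x).$$
In the last integral $d(x)\le4r$. So $a(y,r)\lesssim1$, and by Fubini,
$$\int\!\!\int_{d(y)}^\infty a(y,r)^2\,\frac{dr}r\,d\mu(y)\lesssim\int\!\!\int_{d(x)/4}^\infty\frac{d(x)}r\,\theta_\mu(x,3r)\frac{dr}r\,d\sigma(x)\lesssim1.$$
If $y=x^u$ and $r\ge d(y)$, then $2r\ge d(x)$ and $B(y,r)\subset B(x,2r)$. By \eqref{eqiota}, we conclude that
\begin{equation}\label{eqJsigma}
J(\mu)\lesssim1+\int\!\!\int_{d(x)}^\infty\iota_\sigma(x,r)^2\,\frac{dr}r\,d\sigma(x).
\end{equation}

Call a ball $Q=B(z,R)$ \emph{active} if $z\in F$, $R$ is an integer power of $2$, and $R\ge s(z)$. For such a ball, set
$$\EE(Q)=\iota_\sigma(z,R)^2\,\sigma(Q).$$
Let $\mathcal N$ be a maximal separated family of active balls. Suppose that $r\ge d(x)$, and let $R\in[4r,8r)$ be a power of $2$. There is $z'\in F$ with $|x-z'|+s(z')<2r$. By maximality, there is $B(z,R)\in\mathcal N$ with $|z-z'|<R/4$, and this ball contains $B(x,r)$. So \eqref{eqJsigma} and \eqref{eqiota} give
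\begin{equation}\label{eqJN}
J(\mu)\lesssim1+\sum_{Q\in\mathcal N}\EE(Q).
\end{equation}

\subsection{The doubling balls}
Fix $b=2\cdot32^{2n+4+N}$. An active ball $Q$ of radius $R$ is \emph{large} if $R\ge r_0/64$. It is \emph{doubling} if it is not large and $\sigma(32Q)\le b\,\sigma(Q)$.

\begin{lemm}\label{lemdb}
Let $\mathcal F$ be a separated family of active balls, each of which is large or doubling. Then $\sum_{Q\in\mathcal F}\EE(Q)\lesssim1+\Lambda\DD$.
\end{lemm}

\begin{proof}
Since $\sigma$ is finite, $\EE(Q)\lesssim R^{-2n}\sigma(Q)$. So the large balls contribute at most a constant.

Let $Q=B(z,R)$ be doubling. We freeze $\eta$ at the value
$$e_Q=\frac{\int\phi_Q\,\eta\,d\sigma}{\int\phi_Q\,d\sigma},\qquad\phi_Q(y)=\min\big(1,(2-|y-z|/R)_+\big).$$
The function $\phi_Q$ is an average of characteristic functions of balls centered at $z$. So \eqref{eqF} gives $|e_Q-\eta(z)|\le\frac12$, and hence $\frac12\le|e_Q|\le1$. Let $\alpha_Q$ and $I_Q$ be the quantities in Lemma \ref{leminv} for $e=e_Q$. By that lemma and Cauchy--Schwarz,
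$$\EE(Q)\lesssim\alpha_Q^2\,\sigma(Q)+\int_{10Q}I_Q^2\,d\sigma.$$

Choose $f$ realizing at least half of the supremum that defines $\alpha_Q$, and put
$$\psi_Q=f-\frac{\int f\,d\sigma}{\int\phi_Q\,d\sigma}\,\phi_Q.$$
This function is supported in $10Q$ and has mean zero. Since $Q$ is doubling, $\Lip\psi_Q\lesssim1/R$. Moreover, $\int f(\eta-e_Q)\,d\sigma=\int\eta\,\psi_Q\,d\sigma$. By \eqref{eqF}, $\sigma(Q)\,\sigma(32Q)\lesssim R^{2n}$. So Lemma \ref{lemriesz} gives, summing over the doubling balls of $\mathcal F$,
$$\sum_Q\alpha_Q^2\,\sigma(Q)\lesssim\sum_Q\frac1{\sigma(32Q)}\Big|\int\eta\,\psi_Q\,d\sigma\Big|^2\lesssim1.$$

Since $s(z)<32R\le r_0$, we have $M(z,32R)\le\Lambda$, and thus $\|V\|(10Q)\lesssim\Lambda R^m$. By Cauchy--Schwarz,
$$I_Q(x)^2\lesssim\Lambda\,D(x,r)\quad\text{for }x\in10Q\text{ and }32R\le r\le64R.$$
For such $x$ and $r$ we have $d(x)\le11R<r<r_0$. The balls $10Q$ of each radius have bounded overlap. Therefore
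$$\sum_Q\int_{10Q}I_Q^2\,d\sigma\lesssim\Lambda\sum_Q\int_{10Q}\int_{32R}^{64R}D(x,r)\frac{dr}r\,d\sigma(x)\lesssim\Lambda\DD,$$
which completes the proof.
\end{proof}

\subsection{The non-doubling balls}
For $Q\in\mathcal N$, let $j(Q)$ be the least integer $j\ge0$ such that the active ball $32^jQ$ is large or doubling. For $j=j(Q)$ we have $\sigma(Q)\le b^{-j}\sigma(32^jQ)$. So by \eqref{eqiota} and the choice of $b$,
$$\EE(Q)\le32^{(2n+4)j}\,b^{-j}\,\EE(32^jQ)=2^{-j}\,32^{-Nj}\,\EE(32^jQ).$$
For fixed $j$, a volume count shows that $\{32^jQ:Q\in\mathcal N,\ j(Q)=j\}$ is the union of at most $C\,32^{Nj}$ separated families. Applying Lemma \ref{lemdb} to each of them, we get
$$\sum_{Q\in\mathcal N}\EE(Q)\lesssim\sum_{j\ge0}2^{-j}(1+\Lambda\DD).$$
Together with \eqref{eqJN}, this proves Proposition \ref{propB}. The proofs of Theorems \ref{teo1} and \ref{teo2} are now complete. \qed

\section{Proof of Theorem \ref{teo3}}

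First we check that $\delta V$ is a measure, by the usual covering argument. Let $X\in C_c^1(U;\R^N)$ and $E_X=E\cap\supp X$. Given a small $t>0$, cover the compact set $E_X$ by finitely many balls $B(x_i,r_i)$ with $x_i\in E_X$, $r_i<t$ and $\sum_ir_i^n\lesssim\HH^n(E_X)+t$. Take a smooth function $0\le\phi\le1$ which equals $1$ near $E_X$, is supported in $\bigcup_iB(x_i,2r_i)$, and satisfies $|\nabla\phi|\lesssim\sum_ir_i^{-1}\chi_{B(x_i,2r_i)}$. Since $V$ is stationary in $U\setminus E$, the bound on the area ratios gives
$$|\delta V(X)|=|\delta V(\phi X)|\lesssim\sum_i\big(\|DX\|_\infty r_i^m+\|X\|_\infty r_i^n\big).$$
Letting $t\to0$, we obtain $|\delta V(X)|\lesssim\|X\|_\infty\HH^n(E_X)$. Hence $V$ has locally bounded first variation, and $\sigma=\|\delta V\|=f\,\HH^n|_E$ for some bounded function $f$.

The measure $\HH^n|_E$ has positive upper density at $\HH^n$-almost every point of $E$. By the differentiation theorem, $\sigma$ is therefore concentrated on $\Sigma_V\cap E$. The set $\Sigma_V$ is $n$-rectifiable by Theorem \ref{teo1}, while $E$ is purely $n$-unrectifiable. So $\HH^n(\Sigma_V\cap E)=0$, and thus $\sigma=0$. \qed

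\begin{thebibliography}{NToV2}

\bibitem[Al1]{All72} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem[Al2]{All75} W.~K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975).

\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[AT]{AT} J. Azzam and X. Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. 25 (2015).

\bibitem[DT]{DT} D. D\k{a}browski and X. Tolsa, \emph{The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem}, arXiv:2402.08615.

\bibitem[DM]{DM} G. David and P. Mattila, \emph{Removable sets for Lipschitz harmonic functions in the plane}, Rev. Mat. Iberoamericana 16 (2000).

\bibitem[DS]{DS} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$}, Ast\'erisque 193 (1991).

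\bibitem[DGS]{DGS} E. De Giorgi and G. Stampacchia, \emph{Sulle singolarit\`a eliminabili delle ipersuperficie minimali}, Atti Accad. Naz. Lincei Rend. 38 (1965).

\bibitem[DeM]{DeM} L. De Masi, \emph{Rectifiability of the free boundary for varifolds}, Indiana Univ. Math. J. 70 (2021).

\bibitem[Fe]{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem[Gi]{GS} D. Girela-Sarri\'on, \emph{Geometric conditions for the $L^2$-boundedness of singular integral operators with odd kernels with respect to measures with polynomial growth in $\R^d$}, J. Anal. Math. 137 (2019).

\bibitem[HL]{HL} R. Harvey and H.~B. Lawson, \emph{Extending minimal varieties}, Invent. Math. 28 (1975).

\bibitem[JNRT]{JNRT} B. Jaye, F. Nazarov, M.~C. Reguera and X. Tolsa, \emph{The Riesz transform of codimension smaller than one and the Wolff energy}, Mem. Amer. Math. Soc. 266 (2020).

\bibitem[JNT]{JNT} B. Jaye, F. Nazarov and X. Tolsa, \emph{The measures with an associated square function operator bounded in $L^2$}, Adv. Math. 339 (2018).

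\bibitem[Man]{Man} C. Mantegazza, \emph{Curvature varifolds with boundary}, J. Differential Geom. 43 (1996).

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem[NV]{NV} A. Naber and D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. 22 (2020).

\bibitem[NToV1]{NToV} F. Nazarov, X. Tolsa and A. Volberg, \emph{On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1}, Acta Math. 213 (2014).

\bibitem[NToV2]{NToV2} F. Nazarov, X. Tolsa and A. Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions}, Publ. Mat. 58 (2014).

\bibitem[NTrV]{NTrV} F. Nazarov, S. Treil and A. Volberg, \emph{Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces}, Int. Math. Res. Not. (1998), no.~9.

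\bibitem[Op]{OAI} OpenAI, \emph{Riesz transforms and uniform rectifiability in higher codimension}, preprint, September 2026.

\bibitem[PPT]{PPT} L. Prat, C. Puliatti and X. Tolsa, \emph{$L^2$-boundedness of gradients of single layer potentials and uniform rectifiability}, Anal. PDE 14 (2021).

\end{thebibliography}

\end{document}
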